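\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\pD}{{}^pD^{\le 0}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\sh}{sh}
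\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Integrality of $L^2$-Betti numbers of projective manifolds with linear fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that all $L^2$-Betti numbers and all $L^2$-Hodge numbers of a complex projective manifold are integers if its fundamental group is a torsion-free subgroup of $\GL_n(\C)$. If torsion is allowed, the $L^2$-Betti numbers have the denominators predicted by the strong Atiyah conjecture. This also holds for the induced covering of any algebraic variety which maps to such a manifold. No asphericity, curvature or largeness condition is imposed.

We identify each $L^2$-Betti number with the Euler characteristic of a perverse sheaf on the Shafarevich variety. This rests on an $L^2$-vanishing theorem for such sheaves, which we obtain from Hodge theory and from Morse inequalities for $p$-adic local systems.
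\end{abstract}

\section{Introduction}

Atiyah \cite{At} asked which values the $L^2$-Betti numbers of a closed manifold can take. His index theorem shows that their alternating sum is an integer, but it does not control the individual terms. The expected answer is usually phrased as follows.

\begin{definition}
For a group $\Gamma$ let $\Lambda(\Gamma)\subset\Q$ be the additive group generated by the numbers $1/|F|$, where $F$ runs through the finite subgroups of $\Gamma$. Let $\hat Y\to Y$ be a $\Gamma$-covering of a space of finite homotopy type. It satisfies the \emph{strong Atiyah conjecture} if $b^{(2)}_j(\hat Y;\Gamma)\in\Lambda(\Gamma)$ for all $j$.
\end{definition}

Building on Linnell's work, Schick \cite{Sch} used approximation to prove this for a large class of torsion-free groups. Farkas and Linnell \cite{FL} then treated congruence subgroups. Hence every finitely generated subgroup of $\GL_n(\C)$ has a subgroup of finite index for which the conjecture holds. Returning to the whole group, however, puts that index into the denominators. The strong conjecture for linear groups has remained open (see the discussion in \cite{JKS}).

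We prove it for the coverings which come from complex projective manifolds.

\begin{definition}\label{def:Gamma}
Let $X$ be a connected complex projective manifold and $n\ge1$. Let $\Gamma_n(X)$ be the quotient of $\pi_1(X)$ by the intersection of the kernels of all homomorphisms $\pi_1(X)\to\GL_n(\C)$. We write $\hat X\to X$ for the corresponding covering.
\end{definition}

\begin{theorem}\label{main}
Let $\Gamma=\Gamma_n(X)$. Let $Y$ be a complex algebraic variety, possibly singular or non-compact, with a morphism $Y\to X$, and let $\hat Y$ be the pull-back of $\hat X$. Then
\[ b^{(2)}_j(\hat Y;\Gamma)\in\Lambda(\Gamma)\qquad\text{for all } j.\]
\end{theorem}

If $\pi_1(X)$ embeds in $\GL_n(\C)$, then $\hat X$ is the universal covering, and we get:

\begin{corollary}\label{cor:main}
The universal covering of a complex projective manifold whose fundamental group is linear over $\C$ satisfies the strong Atiyah conjecture. If this group is torsion-free, all $L^2$-Betti numbers are integers.
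\end{corollary}

In the torsion-free case the $L^2$-Hodge numbers are integers as well; this is Theorem \ref{hodge}.

\begin{remark}
These are statements about algebraic varieties. We do not prove the conjecture for arbitrary matrices over $\Q\Gamma$, that is, for all finite complexes with linear fundamental group.
\end{remark}

The proof gives a formula for each $L^2$-Betti number. To state it we fix notation which is used throughout.

Let $\Gamma=\Gamma_n(X)$. Choosing a very general point in each irreducible component of $\Hom(\pi_1X,\GL_n)$ embeds $\Gamma$ in a finite product of copies of $\GL_n(\C)$. Therefore $\Gamma$ has a chain $\Gamma^0\supset\Gamma^1\supset\cdots$ of torsion-free normal subgroups of finite index with trivial intersection. Put
\[ d_m=[\Gamma^0:\Gamma^m],\qquad W_m=\Q[\Gamma^0/\Gamma^m],\qquad X^0=\hat X/\Gamma^0 .\]

The manifold $\hat X$ is holomorphically convex. For linear $\pi_1(X)$ this is the theorem of Eyssidieux, Katzarkov, Pantev and Ramachandran \cite{EKPR}; for the form used here see \cite[Theorem 1.2]{BBT}. So there is a proper equivariant surjection with connected fibers from $\hat X$ to a normal Stein space $\hat S$. The action of $\Gamma$ on $\hat S$ is proper, and hence $\Gamma^0$ acts freely. The quotient is the \emph{Shafarevich morphism}
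\[ \sh\colon X^0\longrightarrow S=\hat S/\Gamma^0 .\]
We regard $W_m$ as a local system on $S$ and on every space over $S$.

For a compact variety $Z$ over $S$ and a constructible complex $\cK$ on $Z$, set
\[ b^j(Z,\cK)=\lim_{m\to\infty}\frac{\dim H^j(Z,\cK\otimes W_m)}{d_m}.\]
This is an $L^2$-Betti number by Lemma \ref{approx}. Let $\cG(Z)$ be the smallest triangulated category of constructible complexes on $Z$ which is closed under direct summands and contains $Rf_*\Q_Y$ for every morphism $f\colon Y\to Z$ from a projective manifold.

\begin{theorem}\label{vanishing}
Every perverse sheaf $P\in\cG(S)$ satisfies $b^j(S,P)=0$ for $j\ne0$ and $b^0(S,P)=\chi(S,P)$.
\end{theorem}

\begin{corollary}\label{formula}
For every $\cK\in\cG(S)$ we have $b^j(S,\cK)=\chi(S,\pH^j\cK)$. In particular,
\[ b_j^{(2)}(\hat X;\Gamma)=\frac{\chi\bigl(S,\pH^j(R\sh_*\Q_{X^0})\bigr)}{[\Gamma:\Gamma^0]} .\]
\end{corollary}

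The model for Theorem \ref{vanishing} is generic vanishing for perverse sheaves on abelian varieties, due to Kr\"amer and Weissauer \cite{KW} and to Schnell \cite{Schn}. Di Cerbo and Lombardi \cite{DL} applied generic vanishing to the $L^2$-Betti numbers of Albanese coverings. For non-abelian groups, $L^2$-vanishing on K\"ahler manifolds begins with Gromov \cite{Gro}. It was developed further by Eyssidieux \cite{E1}, for variations of Hodge structure, and by Jost and Zuo \cite{JZ}.

The closest earlier results are those of Deng and Wang, which follow work of Arapura and Wang \cite{AW}. They show that perverse sheaves have non-negative Euler characteristic on a projective manifold with a large linear representation \cite{DW1}. They also prove a partial $L^2$-vanishing theorem, which gives the sign of $\chi(X,K_X)$ \cite{DW2}. As in their work, and in the work of Katzarkov \cite{Ka}, Zuo \cite{Zuo} and Eyssidieux \cite{E2} on Shafarevich maps, we play unbounded $p$-adic representations against variations of Hodge structure.

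In the $p$-adic case we twist by high tensor powers of the representation. By a theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ}, this does not change normalized $L^2$-Betti numbers. The harmonic map to the building makes the twisted cohomology accessible to Morse theory, and the critical points outside the middle index turn out to be negligible.

In the Hodge theoretic case we show that the Chern classes of the Hodge bundles act by zero on $L^2$-cohomology. We then apply the hard Lefschetz theorem, as do Gromov \cite{Gro} and Bhatt, Schnell and Scholze \cite{BSS}.

\subsection*{Organization of the paper}
Section \ref{sec:complexes} collects the facts we need about constructible complexes. Sections \ref{sec:padic} and \ref{sec:vhs} treat the two kinds of representations. Section \ref{sec:proofs} combines them in an induction on dimension and proves Theorems \ref{vanishing} and \ref{main}. Section \ref{sec:gen} extends the result to $L^2$-Hodge numbers.

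\section{$L^2$-Betti numbers of constructible complexes}\label{sec:complexes}

The space $S$ is Moishezon, hence an algebraic space. We therefore let \emph{variety} mean a reduced separated algebraic space of finite type over $\C$. Sheaves are taken in the classical topology, with rational coefficients unless stated otherwise. We write $h^j$ and $h^j_c$ for the dimensions of $H^j$ and $H^j_c$.

A complex $\cK$ lies in $\pD$ if $\mathcal H^i\cK$ vanishes on every stratum of dimension greater than $-i$. For a connected variety $Z$ over $S$, we denote by $\Delta_Z$ the image of $\pi_1(Z)$ in $\Gamma^0$.

\begin{lemma}\label{approx}
Let $Z$ be a connected compact variety over $S$ and $\cK$ a constructible complex on $Z$. The limit defining $b^j(Z,\cK)$ exists. If $V$ is a finite-dimensional representation of $\Delta_Z$ over a field which embeds in $\C$, then
\[ \lim_{m\to\infty}\frac{h^j(Z,\cK\otimes W_m\otimes V)}{d_m}=\dim V\cdot b^j(Z,\cK).\]
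\end{lemma}

\begin{proof}
Put $\Delta=\Delta_Z$. Triangulate $Z$ so that $\cK$ is represented by a bounded complex of sheaves which are constant of finite rank on the open simplices \cite[Section 8.1]{KS}. The cellular cochains form a bounded complex $C$ of finitely generated free $\Q\Delta$-modules. For each $\Delta$-module $W$, the complex $C\otimes_\Delta W$ computes $H^*(Z,\cK\otimes W)$.

As a $\Delta$-module, $W_m$ is a multiple of $\Q[\Delta/\Delta\cap\Gamma^m]$. L\"uck's approximation theorem \cite{L1} says that the normalized ranks of a matrix over $\Q\Delta$ on these modules converge to its von Neumann rank. By \cite{J} the same is true over $\C\Delta$.

Tensoring with $V$ applies $\gamma\mapsto\gamma\otimes V(\gamma)$ to the matrices of $C$. For a sofic group, and thus for $\Delta$, this multiplies von Neumann ranks by $\dim V$ \cite[Theorem 1.1]{BJ}.
\end{proof}

We use the decomposition theorem in the following form \cite[6.2.5, 6.2.10]{BBD}, \cite{Sa}. Let $f\colon Y\to Z$ be a morphism from a projective manifold. Then $Rf_*\Q_Y$ is a direct sum of shifts of simple perverse sheaves $Q$. If $Z$ has an ample line bundle with Chern class $c$, then $c^a\colon H^{-a}(Z,Q)\to H^a(Z,Q)$ is bijective for all $a\ge0$.

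\begin{lemma}\label{geometric}
Let $Z$ be a compact variety.
\begin{enumerate}
\item For every morphism of varieties $f\colon Y\to Z$, the complexes $Rf_!\Q_Y$ and $Rf_*\Q_Y$ lie in $\cG(Z)$.
\item The categories $\cG$ are preserved by Verdier duality and by restriction to closed subvarieties.
\item Let $\cK\in\cG(Z)$. Every simple constituent of $\pH^i\cK$ is a shifted direct summand of some $Rf_*\Q_Y$, with $Y$ a connected projective manifold. In particular $\pH^i\cK\in\cG(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The generators are self-dual up to shift, so duality preserves $\cG(Z)$.

By Chow's lemma and resolution of singularities, a dense open subset of $Y$ has a smooth projective compactification over $Z$. Induction on $\dim Y$ now gives $Rf_!\Q_Y\in\cG(Z)$. Duality gives $Rf_*\Q_Y\in\cG(Z)$ for smooth $Y$. The Mayer--Vietoris triangle of a resolution and induction extend this to all $Y$.

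Stability under restriction follows from (1) and proper base change. Finally, (3) holds for the generators by the decomposition theorem, and it passes to cones and summands.
\end{proof}

\begin{lemma}\label{size}
Fix a Whitney stratification of a compact variety $B$. There is a constant $C$ such that every local system $L$ on a stratum $B_\alpha$ satisfies
\[ h^j_c(B_\alpha,L)\le C\rk L,\qquad h^j(B,\IC(L))\le C\rk L .\]
\end{lemma}

\begin{proof}
Fix a compatible triangulation. On a locally closed union of simplices, cohomology is computed by a finite complex made of a bounded number of copies of the stalks. This gives the first bound. It also shows that direct image under the inclusion of an open union of strata increases the maximal total dimension of a stalk by at most a constant factor. By Deligne's formula, $\IC(L)$ arises from $L$ by boundedly many such direct images and truncations.
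\end{proof}

\section{Unbounded $p$-adic representations}\label{sec:padic}

In this section $\K$ is a finite extension of some $\Q_p$, with valuation ring $\mathcal O$, uniformizer $\varpi$ and residue field $\kappa$. We normalize $\log|\varpi|=-1$.

\begin{definition}
A representation $\sigma\colon\Delta\to\GL_N(\K)$ is \emph{basic} if it is unbounded and of one of two kinds:
\begin{enumerate}
\item $N=1$ and $\sigma(\Delta)\subset\varpi^{\Z}$;
\item the Zariski closure of $\sigma(\Delta)$ is a split simple group of adjoint type, acting on its Lie algebra $\K^N$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{basic}
If $\Delta$ has an unbounded semisimple representation over a $p$-adic field, then a subgroup of finite index has a basic representation. The image of a basic representation has no non-trivial bounded normal subgroup.
\end{lemma}

\begin{proof}
Pass to a subgroup of finite index and a larger field, so that the Zariski closure is connected, reductive and split. It maps by an isogeny to a product of copies of $\GL_1$ and adjoint simple groups. The image of $\Delta$ in one of the factors is unbounded. If that factor is $\GL_1$, compose with the valuation.

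The second assertion is clear for the first kind. For the second kind, a non-trivial normal subgroup is Zariski dense, and so acts absolutely irreducibly. If it were bounded, its $\mathcal O$-span would be a lattice in $\End(\K^N)$ normalized by $\sigma(\Delta)$. Since $\det\sigma=1$, this would make $\sigma$ bounded.
\end{proof}

The aim of the section is the following estimate. We call a rational local system \emph{integral} if its monodromy preserves a lattice.

\begin{proposition}\label{padic}
Let $Y$ be a connected projective manifold and $\sigma$ a basic representation of $\pi_1(Y)$ of dimension $N$. There is a morphism $g\colon Y\to B$ onto a projective variety of dimension $e>0$ which contracts every connected closed subvariety on which $\sigma$ is trivial.

Moreover, every dense Zariski open subset of $B$ contains a smaller one, $B^\circ$, with the following properties.
\begin{enumerate}
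\item On $g^{-1}(B^\circ)$, the local system $\sigma$ is the pull-back of a local system $V$ on $B^\circ$.
\item There is a sequence $\epsilon_k\to0$ such that for all $k\ge1$, all $j>e$ and all integral local systems $F$ on $B^\circ$,
\[ h^j_c(B^\circ,F\otimes V^{\otimes k})\le\epsilon_k\,N^k\,\rk F .\]
\end{enumerate}
\end{proposition}

A family of norms on the stalks of a $\K$-local system is \emph{split} on an open set if there is a flat basis $v_1,\dots,v_N$ on that set with
\[ \Bigl\|\sum c_iv_i\Bigr\|_x=\max_i|c_i|\exp f_i(x). \]
We call the $f_i$ the \emph{weights} of the splitting.

We quote the theory of harmonic maps to buildings and of the associated reduction map. It is due to Gromov and Schoen \cite{GS}, Katzarkov \cite{Ka} and Eyssidieux \cite{E2}. For the statements below see also \cite[Theorems A and C]{DM}, \cite[Theorem H]{CDY} and \cite[Section 2.4]{DW1}. We view points of the building as norms on $\K^N$, as in \cite{La}.

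\begin{theorem}\label{KE}
Let $Y$ and $\sigma$ be as in Proposition \ref{padic}.
\begin{enumerate}
\item The local system $\sigma$ carries a continuous family of norms. Outside a proper closed subvariety it is locally split with pluriharmonic weights $f_i$.
\item There are a finite Galois cover $Y'\to Y$ with $Y'$ normal, a morphism $Y'\to A$ to an abelian variety, and holomorphic one-forms $\theta_1,\dots,\theta_N$ on $A$. Up to order, the $\theta_i$ and the $2\partial f_i$ have the same pull-backs to $Y'$.
\item Let $Y'\to B'\to A$ be the Stein factorization. The Galois group acts on $B'$. Its quotient $B$ is normal and projective, and the induced map $g\colon Y\to B$ has connected fibers. For an irreducible closed subvariety of $Y$ the following are equivalent: it is contracted by $g$; the restriction of $\sigma$ to it is bounded; all $\theta_i$ vanish on its preimage in $Y'$.
\end{enumerate}
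\end{theorem}

We first prove a Morse inequality for normed local systems. In rank one it is Novikov's inequality. Encoding a real filtration by an extra variable is a standard device of microlocal sheaf theory.

\begin{lemma}\label{morse}
Let $E$ be a $\K$-local system on a complex manifold of dimension $e$, with a norm which is locally split with subanalytic $C^3$ weights. Let $M$ be a compact subanalytic domain with $C^3$ boundary. Assume that:
\begin{itemize}
\item the critical points of the weights in $M$ are non-degenerate;
\item all weights have positive derivative along some outward vector field on $\partial M$.
\end{itemize}
Fix a splitting near each point $x\in M$. Let $\nu_\lambda$ be the number of pairs $(x,i)$ such that $x$ is a critical point of $f_i$ of index $\lambda$. Then
\[ h^j_c(M\setminus\partial M,E)\le\nu_{2e-j}. \]
\end{lemma}

\begin{proof}
For $t\in\R$, let $E_t$ be the sheaf of vectors with $\log\|v\|<t$ on the interior of $M$, extended by zero to $M$. The $E_t$ are the slices of an $\R$-constructible sheaf of $\mathcal O$-modules on $M\times\R$. Its direct image on $\R$ is constructible \cite[Section 8.4]{KS}. Hence the $\mathcal O$-modules $H^j(M,E_t)$ are finitely generated, and they change only at a discrete set of values of $t$.

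Since $E_t=\bigcup_{s<t}E_s$, we have $H^*(M,E_t/E_{t-\delta})=0$ for small $\delta>0$. By proper base change, $H^*(M,E_{t+\delta}/E_t)$ is the hypercohomology of a complex of vanishing cycles on $M$. The stalk of this complex at $x$ is the limit of $H^*(U,E_{t+\delta}/E_t)$ over small compact neighborhoods $U$ of $x$, with $\delta$ small depending on $U$.

We compute this stalk from the splitting. It is the direct sum, over those $i$ with $f_i(x)\equiv t\bmod\Z$, of the groups
\[ H^*_c\bigl(\{y\in U\setminus\partial M: 0\le f_i(y)-f_i(x)<\delta\};\kappa\bigr). \]
Suppose that $x\in\partial M$, or that $x$ is a regular point of $f_i$. Take for $U$ a flow box of a vector field along which $f_i$ increases, outward pointing if $x\in\partial M$. Each flow line meets the displayed set in a half-open interval or not at all, so the group vanishes. If $x$ is a critical point of index $\lambda$, the Morse lemma shows that the group is $\kappa$, placed in degree $2e-\lambda$.

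Each critical pair $(x,i)$ occurs for exactly one $t\in[0,1)$. Therefore
\[ \dim_\kappa H^j(M,E_1/E_0)\le\nu_{2e-j}. \]
Multiplication by $\varpi$ maps $E_1$ isomorphically onto $E_0$. So $H^j(M,E_1)/\varpi$ embeds in $H^j(M,E_1/E_0)$, and by Nakayama's lemma $H^j(M,E_1)$ is generated by $\nu_{2e-j}$ elements. Finally, $H^j(M,E_1)\otimes\K=H^j_c(M\setminus\partial M,E)$.
\end{proof}

To apply this on an open subset of $B$ we need an exhaustion function which does not disturb the Morse indices. Keep the notation of Theorem \ref{KE}, and let $q\colon B'\to B$ be the quotient map. For $\mu\in\C^N$ put $\theta_\mu=\sum\mu_i\theta_i$.

Choose an embedding $B\subset\PP^r$ such that $B^\circ=B\cap\{z_0\ne0\}$ is non-empty and smooth, and $q$ is \'etale over it. Such sets $B^\circ$ exist inside any dense Zariski open subset.

\begin{lemma}\label{barrier}
There are a non-zero homogeneous polynomial $\Psi$ on $\C^N$ and a constant $C$ with the following property. For every finite set $I\subset\Z^N$ there are a subanalytic $C^3$ function $\psi$ on $B^\circ$ and a compact subanalytic domain $M\subset B^\circ$ with $C^3$ boundary such that:
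\begin{enumerate}
\item $B^\circ$ is obtained from $M$ by attaching an open collar.
\item For $\mu\in I$, the form $\alpha_\mu=\re\theta_\mu+q^*d\psi$ has at most $C$ zeros on $q^{-1}(M)$, all of them non-degenerate.
\item All these $\alpha_\mu$ are positive on the lift of one outward vector field on $\partial M$.
\item If $\mu\in I$ and $\Psi(\mu)\ne0$, every zero of $\alpha_\mu$ on $q^{-1}(M)$ has index $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $B'$ equivariantly in a projective manifold to which the maps to $\PP^r$ and $A$ extend. A product of copies of $\PP^{r'}\times\PP^r\times A$, indexed by the Galois group, will do. An invariant semialgebraic metric on this manifold induces metrics on $q^{-1}(B^\circ)$ and on $B^\circ$. The forms $\theta_\mu$ and the differentials of $C^1$ functions on $\PP^r$ are bounded for these metrics.

Choose an algebraic Whitney stratification of $B'$ with open stratum $q^{-1}(B^\circ)$ which satisfies Thom's condition for the functions $z_0/z_i$ \cite{Hi}. The condition says the following. If points of the open stratum converge to a point $x$ with $z_0(x)=0\ne z_i(x)$, then every limit of the spaces $\ker d(z_0/z_i)$ contains the tangent space of the stratum through $x$.

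\smallskip\noindent
\emph{Step 1: the polynomial.}
Let $\Sigma_\mu$ be the set of $x\in B'$ at which $\theta_\mu$ vanishes on the tangent space of the stratum. By Whitney's condition (a), the set of pairs $(x,\mu)$ with $x\in\Sigma_\mu$ is closed and algebraic.

If $\Sigma_\mu$ contains an irreducible curve, then $\theta_\mu$ vanishes on that curve. By Theorem \ref{KE}(3), the $\mu$ for which $\theta_\mu$ vanishes on a given curve form a proper subspace of $\C^N$. This subspace depends only on the image in $H_1(A;\Z)$ of the first homology of the normalized curve, so only countably many subspaces occur. Hence $\Sigma_{\mu_0}$ is finite for some $\mu_0$. (Compare \cite{Si2} and \cite{LP} for this kind of argument.)

Choose a linear form $\ell$ on $\PP^r$ without zeros on $q(\Sigma_{\mu_0})$. The $\mu$ for which $q(\Sigma_\mu)$ meets $\{\ell=0\}$ form a closed algebraic cone which misses $\mu_0$. Let $\Psi\ne0$ be a homogeneous polynomial vanishing on this cone. We call $\mu$ \emph{good} if $\Psi(\mu)\neq0$.

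\smallskip\noindent
\emph{Step 2: the exhaustion.}
Put $\tau=|\ell(z)|^2/\|z\|^2$. Given $I$, choose $\delta>0$ so that $\tau>\delta$ on $q(\Sigma_\mu)$ for all good $\mu\in I$. Set
\[ \beta=\max(\delta-\tau,0)^4,\qquad \psi_0=\log\frac{(\tau+\beta)\|z\|^2}{|z_0|^2}. \]
Then $\psi_0$ is a $C^3$ exhaustion function of $B^\circ$. On $\{\tau>\delta\}$ it equals $\log|\ell/z_0|^2$, which is pluriharmonic.

We claim that there are $c,\epsilon>0$ such that for all good $\mu\in I$
\begin{equation}\label{nozero}
|\re\theta_\mu+\epsilon\,q^*d\psi_0|\ge c\qquad\text{on } q^{-1}(B^\circ\cap\{\tau\le\delta\}).
\end{equation}
Otherwise there are a good $\mu\in I$, numbers $\epsilon_l\to0$ and points $x_l$ in this set at which the left side tends to $0$. We may assume $x_l\to x\in B'$.

If $z_0(x)\ne0$, then clearly $x\in\Sigma_\mu$. If $z_0(x)=0\ne z_i(x)$, then $d\psi_0+d\log|z_0/z_i|^2$ is bounded near $x$. So $\re\theta_\mu$ tends to $0$ on the complex subspaces $\ker d(z_0/z_i)$ at the points $x_l$, and Thom's condition again gives $x\in\Sigma_\mu$. Since $\tau(q(x))\le\delta$, this contradicts the choice of $\delta$.

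Next, $|d\psi_0|\to\infty$ as $\psi_0\to\infty$. If not, the curve selection lemma would give an arc of finite length on which $d\psi_0$ is bounded and $\psi_0$ is unbounded. Let $M=\{\psi_0\le R\}$, with $R$ so large that $\epsilon|d\psi_0|>1+|\theta_\mu|$ over $\{\psi_0\ge R\}$ for all $\mu\in I$. The gradient flow of $\psi_0$ gives (1).

\smallskip\noindent
\emph{Step 3: the perturbation.}
Let $\mathcal F$ be the span of the real and imaginary parts of the functions
\[ \frac{z_i\,\overline{\ell(z)}}{(\tau+\beta)\|z\|^2},\qquad \beta\,\frac{z_i\bar z_j}{\|z\|^2}. \]
On $\{\tau\ge\delta\}$ these equal $z_i/\ell$ and $0$. Their differentials span the cotangent space at every point of $\PP^r$: use the first family where $\tau\ge\delta$ and the second where $\tau<\delta$.

Put $\psi=\epsilon\psi_0+u$, where $u\in\mathcal F$ is generic with $|du|<\min(c,1)$. By Sard's theorem the zeros of each $\alpha_\mu$, $\mu\in I$, are non-degenerate. Property (3) holds for the gradient of $\psi_0$.

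If $\mu$ is good, \eqref{nozero} confines the zeros of $\alpha_\mu$ to $\{\tau>\delta\}$. There $\alpha_\mu$ is locally the differential of a pluriharmonic function, so its non-degenerate zeros have index $e$. This is (4).

Finally, the zero sets of the forms $\alpha_\mu$ on $q^{-1}(B^\circ)$ belong to a single semialgebraic family, with parameters $\mu$, $\delta$, $\epsilon$ and the coefficients of $u$. The number of their connected components is therefore bounded by a constant $C$ which does not depend on $I$. This gives (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{padic}]
Take $g\colon Y\to B$ from Theorem \ref{KE}. Since $\sigma$ is unbounded, $e=\dim B>0$. Choose $B^\circ$ as above, so small that $g$ is a smooth fibration over it and that every fiber over it meets the set where the norm is split.

The image under $\sigma$ of the fundamental group of such a fiber is bounded. It is also normal, because $\pi_1(g^{-1}B^\circ)\to\pi_1(Y)$ is onto. By Lemma \ref{basic} it is trivial, which proves (1).

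The forms $\partial f_i$ vanish along these fibers. So the norm is locally constant on a connected dense open subset of each fiber, and by continuity on the whole fiber. It therefore descends to $V$. Local holomorphic sections of $g$ show that the descended norm is locally split everywhere on $B^\circ$. Up to order, the differentials of its weights pull back to $\re\theta_1,\dots,\re\theta_N$ on $B'$.

Fix $k$. To a word $w=(i_1,\dots,i_k)\in\{1,\dots,N\}^k$ assign the vector $\mu(w)\in\Z^N$ which counts its letters. Apply Lemma \ref{barrier} to the set $I$ of all $\mu(w)$.

Give $F\otimes\K$ the locally constant norm defined by an invariant lattice. Give $F\otimes V^{\otimes k}$ the tensor product norm multiplied by $\exp\psi$. Its weights are the functions $f_{i_1}+\dots+f_{i_k}+\psi$, each repeated $\rk F$ times. Their differentials pull back to the forms $\alpha_{\mu(w)}$. For $j>e$, Lemma \ref{morse} now gives
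\[ h^j_c(B^\circ,F\otimes V^{\otimes k})\le C\,\rk F\cdot\#\{w:\Psi(\mu(w))=0\}. \]

It remains to show that $\Psi(\mu(w))=0$ has probability tending to $0$ for a uniformly random word $w$. For $N=1$ the probability is $0$, so let $N\ge2$. As $\Psi$ is homogeneous, it does not vanish identically on the hyperplane $\sum\mu_i=k$, on which we use the coordinates $\mu_1,\dots,\mu_{N-1}$.

By Chebyshev's inequality, $\mu(w)$ lies in a cube of side $D\sqrt k$ except with probability $O(D^{-2})$. For fixed $D$ this cube contains $O(k^{(N-2)/2})$ integral zeros of $\Psi$. By Stirling's formula each of them has probability $O(k^{-(N-1)/2})$. Let first $k$ and then $D$ tend to infinity.
\end{proof}

\section{Variations of Hodge structure}\label{sec:vhs}

If there is no basic representation, we use the following substitute for Proposition \ref{padic}.

\begin{proposition}\label{vhs}
Let $Y$ be a connected projective manifold with a morphism to $X^0$. Suppose that $\Delta_Y$ is infinite and that none of its subgroups of finite index has a basic representation. After replacing $Y$ by a connected finite \'etale cover, there are a morphism $g\colon Y\to B$ onto a projective variety of positive dimension and an ample class $c$ on $B$ such that:
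\begin{enumerate}
\item $g$ contracts every connected closed subvariety $Z$ with $\Delta_Z=1$;
\item cup product with $g^*c$ on $H^*(Y,W_m)$ has rank $o(d_m)$.
\end{enumerate}
\end{proposition}

We need two lemmas. In both, $(Y,\omega)$ is a compact K\"ahler manifold, $V$ is a polarized complex variation of Hodge structure on $Y$, and $\hat Y$ is a Galois covering on which the local system $V$ is trivial.

The flat connection of $V$ has the form $\nabla+\theta+\theta^*$. Here $\nabla$ preserves the Hodge metric and the Hodge decomposition and has curvature $-[\theta,\theta^*]$. The Higgs field $\theta$ is holomorphic, and $\theta(\xi)$ is nilpotent for every tangent vector $\xi$. The first lemma is a version of the K\"ahler hyperbolicity of period maps (compare \cite{E1}).

\begin{lemma}\label{potential}
There is a smooth function $\varphi$ on $\hat Y$ such that $d\varphi$ and $\partial\bar\partial\varphi$ are bounded and $\partial\bar\partial\varphi(\xi,\bar\xi)\ge\|\theta(\xi)\|^2$ for all $\xi\in T^{1,0}\hat Y$.
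\end{lemma}

\begin{proof}
Let $V_0$ be the flat bundle $V$ on $\hat Y$, equipped with a constant metric and Higgs field $0$. The diagonal in $U=\End V\oplus\End V_0$ is a flat subbundle. Let $\pi$ be the orthogonal projection onto it. Let $w$ be a flat generator of its determinant, viewed as a section of an exterior power of $U$. Put $\varphi=\log\|w\|^2$.

Restrict to a holomorphic disc with coordinate $z$. Put $a=\theta(\partial_z)$, and let $\Theta=\operatorname{ad}a\oplus0$ act on $U$ and on its exterior powers. Flatness means $\nabla_zw=-\Theta w$ and $\nabla_{\bar z}w=-\Theta^*w$. Also $\nabla_{\bar z}\Theta=0$. Hence
\[ \partial_z\|w\|^2=-2\langle\Theta w,w\rangle,\qquad
\partial_z\partial_{\bar z}\|w\|^2=2\|\Theta w\|^2+2\|\Theta^*w\|^2 . \]
Write $\perp$ for the component orthogonal to $w$. With the Hilbert--Schmidt norm on $\End U$ we get
\[ \partial_z\partial_{\bar z}\varphi
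=2\,\frac{\|(\Theta w)^\perp\|^2+\|(\Theta^*w)^\perp\|^2}{\|w\|^2}
=2\,\|[\Theta,\pi]\|^2 . \]
Since $Y$ is compact, these formulas give the upper bounds.

At a given point, choose a basis of $V$ which is orthonormal for the Hodge metric and orthogonal for the constant one. The matrix units $E_{ij}$ are mutually orthogonal for both metrics, and $E_{jj}$ has norm $1$ for both. Thus $\pi(0,E_{jj})=\frac12(E_{jj},E_{jj})$, and
\[ [\Theta,\pi](0,E_{jj})=\tfrac12([a,E_{jj}],0). \]
It follows that
\[ \partial_z\partial_{\bar z}\varphi\ge\tfrac12\sum_j\|[a,E_{jj}]\|^2=\sum_{i\ne j}|a_{ij}|^2 . \]
The right side is positive on the compact set of nilpotent matrices of norm $1$. So it is at least a fixed positive multiple of $\|a\|^2$, and it remains to rescale $\varphi$.
\end{proof}

\begin{lemma}\label{zero}
The first Chern class of each Hodge bundle of $V$ acts by zero on the reduced $L^2$-cohomology of $\hat Y$.
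\end{lemma}

\begin{proof}
Let $T$ be the Chern form of the Hodge bundle. It is bounded by a multiple of $\|\theta\|^2$. By Lemma \ref{potential}, a multiple $\eta$ of $i\partial\bar\partial\varphi$ satisfies $-\eta\le T\le\eta$. The form $\eta$ is bounded and is the differential of a bounded form.

For $s\ge0$, the form $\omega_s=\omega+s\eta$ is a complete K\"ahler metric on $\hat Y$ which is bi-Lipschitz to $\omega$. It need not be invariant under deck transformations. All these metrics have the same reduced $L^2$-cohomology $H$. Each defines a norm $\|\cdot\|_s$ on $H$, namely the norm of the harmonic representative.

We claim that $\|\cdot\|_s$ does not depend on $s$. On a complete K\"ahler manifold, the $L^2$-harmonic forms have orthogonal Hodge and Lefschetz decompositions \cite[Section 1]{Gro}. The subspace $H^{p,q}$ consists of the classes with a closed $L^2$-representative of type $(p,q)$, so it is independent of $s$. The Lefschetz operator $L$ on $H$ is also independent of $s$, because $\eta$ has a bounded primitive. Hence the primitive subspaces do not depend on $s$. For a primitive class $\alpha\in H^{p,q}$, the Hodge--Riemann relations express $\|L^r\alpha\|_s^2$ as a universal constant times
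\[ \int_{\hat Y}\bigl(L^{\dim Y-p-q}\alpha\bigr)\wedge\bar\alpha . \]
This number depends only on classes in $H$, and the claim follows.

For $s>0$ we have $-\omega_s/s\le T\le\omega_s/s$. Wedge product with $T$ therefore has norm at most $C/s$ on the $L^2$-forms of $\omega_s$, with $C$ depending only on $\dim Y$. For $\alpha\in H$ we obtain
\[ \|[T]\alpha\|_0=\|[T]\alpha\|_s\le\frac Cs\|\alpha\|_s=\frac Cs\|\alpha\|_0 . \]
Now let $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vhs}]
We first construct a variation with discrete monodromy, by the method of \cite{Si1} and \cite{E2}. Put $\Delta=\Delta_Y$. By Lemma \ref{basic}, every semisimple $p$-adic representation of $\Delta$ is bounded.

By Definition \ref{def:Gamma}, every point $\rho$ of $\mathcal R=\Hom(\pi_1X,\GL_n)$ restricts to a representation of $\Delta$. For $\gamma\in\Delta$, the regular function $\rho\mapsto\operatorname{tr}\rho(\gamma)$ therefore takes algebraic integer values on $\mathcal R(\overline\Q)$. A non-constant regular function on an irreducible variety over $\overline\Q$ omits only finitely many values. So this function is constant on each connected component of $\mathcal R$. The same is then true for the isomorphism class of the semisimplification $(\rho|_\Delta)^{ss}$.

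Since $\Gamma$ embeds in a finite product of copies of $\GL_n(\C)$, some $\rho$ has infinite image on $\Delta$. Then $\sigma=(\rho|_\Delta)^{ss}$ has infinite image too. Otherwise $\rho(\Delta)$ would be infinite and virtually unipotent, and a subgroup of finite index in $\Delta$ would map onto $\Z$. This would give a basic representation of the first kind.

Moving $\rho$ in its component, we may assume that $\rho$ and $\sigma$ are defined over a number field. Restriction of scalars turns $\sigma$ into a semisimple representation of $\Delta$ over $\Q$. It is bounded at every prime, and $\Delta$ is finitely generated, so it preserves a lattice. Its complexification $V$ is the sum of the Galois conjugates $\sigma^\iota=(\rho^\iota|_\Delta)^{ss}$.

Every connected component of $\mathcal R$ contains the monodromy of a polarized complex variation of Hodge structure \cite[Theorem 3]{Si1}. Take such a variation in the component of $\rho^\iota$. Its pull-back to $Y$ is again a variation, hence semisimple, hence isomorphic to $\sigma^\iota$. Thus $V$ underlies a variation on $Y$ with infinite discrete monodromy. After passing to a finite \'etale cover, the monodromy group $\Pi$ is torsion-free.

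Let $Y\to\mathcal D/\Pi$ be the period map of the real variation $V\oplus\overline V$, and let $g\colon Y\to B$ be its Stein factorization. We have $\dim B>0$, since a discrete group which fixes a point of $\mathcal D$ is finite. The product of the determinants of the steps of the Hodge filtration descends to $\mathcal D/\Pi$ and is positive in horizontal directions. It therefore defines an ample line bundle on $B$ \cite[Sections 7 and 9]{Gri}. Let $c$ be its Chern class. A variation with trivial monodromy on a compact variety is locally constant, which proves (1).

For (2), let $\hat Y$ be the $\Delta_Y$-covering. Cup product with a rational cocycle representing $g^*c$ is a map between finite free $\Q\Delta_Y$-complexes. The $L^2$-de Rham isomorphism identifies the induced map on reduced $L^2$-cohomology with wedge product by the Chern form. By Lemma \ref{zero} this map is zero.

In any coefficient system, the total Betti number of the mapping cone is twice the total Betti number of $Y$ minus twice the rank of the cup product. This holds for $L^2$-Betti numbers as well, by the weakly exact cohomology sequence \cite[Theorem 1.21]{L2}. L\"uck's approximation theorem, applied to $Y$ and to the cone, now gives (2).
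\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Theorem \ref{vanishing} follows from a one-sided statement which is suited to induction.

\begin{proposition}\label{induction}
Let $Z$ be a compact variety with a finite morphism to $S$, and let $\cK\in\cG(Z)\cap\pD$. Then $b^j(Z,\cK)=0$ for all $j>0$.
\end{proposition}

\begin{proof}
We use induction on $d=\dim Z$. The case $d=0$ is clear, so let $d>0$ and fix $j>0$.

\smallskip\noindent
\emph{Reductions.}
By Lemma \ref{geometric} and the long exact sequences, we may assume that $\cK=P$ is a simple perverse sheaf and that $Z$ is its support. Then $P$ is a shifted summand of $Rf_*\Q_Y$ for a surjection $f\colon Y\to Z$ from a connected projective manifold.

This property persists when $Y$ is replaced by a connected projective manifold which maps onto it. Resolving a dominant component of $Y\times_SX^0$, we may thus assume that $Y\to S$ factors through $X^0$.

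The group $\Delta_Y$ is infinite. Otherwise a finite cover of $Y$ would map non-constantly to the Stein space $\hat S$. After passing to a finite \'etale cover of $Y$, we are in one of two cases:
\begin{itemize}
\item Case 1: $\Delta_Y$ has a basic representation $\sigma$. Let $g\colon Y\to B$ be as in Proposition \ref{padic}.
\item Case 2: there is a morphism $g\colon Y\to B$ as in Proposition \ref{vhs}.
\end{itemize}

Let $Y\to Z'\to Z$ be the Stein factorization of $f$. By the decomposition theorem, $P$ is a summand of the direct image of a simple perverse sheaf on $Z'$, which is itself a shifted summand of the direct image of $\Q_Y$. So we may replace $Z$ by $Z'$.

Now $Z$ is normal, $f$ has connected fibers, and $\Delta_Z=\Delta_Y$. The fundamental groups of the fibers of $f$ have trivial image in $\Gamma^0$, so $g$ contracts these fibers. Hence $g=t\circ f$ for a surjection $t\colon Z\to B$. Since $Z$ is irreducible and $\dim B>0$, all fibers of $t$ have dimension less than $d$.

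\smallskip\noindent
\emph{The fibers of $t$.}
Choose Whitney stratifications of $Z$ and $B$, adapted to $P$, for which $t$ is a stratified submersion. For all $m$ and $i$, the sheaf
\[ F^i_m=R^it_*(P\otimes W_m) \]
is locally constant on the strata of $B$. Its stalk at $b$ is $H^i(Z_b,P\otimes W_m)$, where $Z_b=t^{-1}(b)$. In particular its ranks are $O(d_m)$.

Let $b$ lie in a stratum $B_\alpha$ of dimension $e_\alpha$. The fiber $Z_b$ meets the strata of $Z$ in codimension $e_\alpha$, so $P|_{Z_b}[-e_\alpha]\in\pD$. The induction hypothesis gives
\begin{equation}\label{fibers}
\rk F^i_m|_{B_\alpha}=o(d_m)\qquad\text{for } i>-e_\alpha .
\end{equation}

\smallskip\noindent
\emph{Case 1.}
Let $e=\dim B$ and $N=\dim\sigma$. Choose $B^\circ$ inside the open stratum as in Proposition \ref{padic}, and put $Z^\circ=t^{-1}(B^\circ)$. Let $P^\circ$ be the extension by zero of $P|_{Z^\circ}$. The induction hypothesis applies to the restriction of $P$ to $Z\setminus Z^\circ$. Hence $b^j(Z,P)\le b^j(Z,P^\circ)$.

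Since $f$ is proper with connected fibers, the local system $\sigma$ on $Z$ restricts to $t^*V$ on $Z^\circ$. Lemma \ref{approx} and the Leray spectral sequence give, for every $k$,
\[ N^k\,b^j(Z,P^\circ)\le\limsup_{m\to\infty}\frac1{d_m}\sum_i h_c^{j-i}(B^\circ,F^i_m\otimes V^{\otimes k}). \]

For $i>-e$ the terms are $o(d_m)$, by \eqref{fibers} and Lemma \ref{size}. For $i\le-e$ we have $j-i>e$. The local system $F^i_m|_{B^\circ}$ is a summand of a higher direct image of $W_m$ under $g$, so it is integral. Proposition \ref{padic} bounds these terms by $\epsilon_kN^k\rk F^i_m$.

Altogether $b^j(Z,P^\circ)\le C\epsilon_k$, with $C$ independent of $k$. Letting $k\to\infty$ gives $b^j(Z,P)=0$.

\smallskip\noindent
\emph{Case 2.}
The complex $Rg_*W_m$ is the direct image of the constant sheaf on a finite \'etale cover of $Y$, so the decomposition theorem applies to it. By the projection formula, $Rt_*(P\otimes W_m)$ is one of its shifted summands. Thus
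\[ Rt_*(P\otimes W_m)\cong\bigoplus_iQ^i_m[-i],\qquad
h^j(Z,P\otimes W_m)=\sum_ih^{j-i}(B,Q^i_m), \]
where the $Q_m^i$ are semisimple perverse sheaves which satisfy the hard Lefschetz theorem for $c$.

Cup product with $c$ respects direct summands. It is injective on $H^{-a}(B,Q^i_m)$ for $a>0$, and $h^{a}(B,Q^i_m)=h^{-a}(B,Q^i_m)$. Proposition \ref{vhs}(2) therefore gives
\[ \sum_i\sum_{a\ne0}h^a(B,Q^i_m)=o(d_m). \]

It remains to bound $h^0(B,Q^j_m)$. Write $Q^j_m=\bigoplus_\alpha\IC(L_{\alpha,m})$, where $L_{\alpha,m}$ is a local system on $B_\alpha$. Then $L_{\alpha,m}$ is a summand of $F_m^{j-e_\alpha}|_{B_\alpha}$. Since $j>0$, its rank is $o(d_m)$ by \eqref{fibers}. Lemma \ref{size} gives $h^0(B,Q^j_m)=o(d_m)$. Hence $b^j(Z,P)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing} and Corollary \ref{formula}]
Let $P\in\cG(S)$ be perverse. Proposition \ref{induction} gives $b^j(S,P)=0$ for $j>0$. It also applies to the Verdier dual of $P$. Since $W_m$ is self-dual, we get $b^j(S,P)=0$ for $j<0$. As $\chi(S,P\otimes W_m)=d_m\chi(S,P)$, it follows that $b^0(S,P)=\chi(S,P)$.

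For $\cK\in\cG(S)$ consider the spectral sequence
\[ E_2^{a,i}=H^a(S,\pH^i\cK\otimes W_m)\ \Longrightarrow\ H^{a+i}(S,\cK\otimes W_m). \]
All terms with $a\ne0$ have dimension $o(d_m)$. Hence $b^j(S,\cK)=\chi(S,\pH^j\cK)$. The formula for $\hat X$ follows from L\"uck's approximation theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y^0=\hat Y/\Gamma^0$, and let $f\colon Y^0\to X^0\to S$ be the composite. By Lemma \ref{geometric}, the complex $Rf_*\Q_{Y^0}$ lies in $\cG(S)$. Put $P=\pH^j(Rf_*\Q_{Y^0})$. L\"uck's approximation theorem and Corollary \ref{formula} give
\[ [\Gamma:\Gamma^0]\cdot b^{(2)}_j(\hat Y;\Gamma)=b_j^{(2)}(\hat Y;\Gamma^0)=\chi(S,P). \]

The map $f$ is equivariant for the finite group $\Gamma/\Gamma^0$. So the integer-valued constructible function $x\mapsto\chi(P_x)$ on $S$ is invariant. Choose an invariant triangulation of $S$ adapted to $P$, in which a simplex is fixed pointwise by its stabilizer. Then
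\[ \chi(S,P)=\sum_{s}(-1)^{\dim s}\chi(P_s), \]
where $s$ runs through the open simplices.

The stabilizer of $s$ in $\Gamma/\Gamma^0$ is isomorphic to the stabilizer $F_s\subset\Gamma$ of a point of $\hat S$ above $s$. Hence the orbit of $s$ consists of $[\Gamma:\Gamma^0]/|F_s|$ simplices. Summing over orbits, we obtain
\[ b^{(2)}_j(\hat Y;\Gamma)=\sum_{[s]}\frac{(-1)^{\dim s}\chi(P_s)}{|F_s|}\in\Lambda(\Gamma).\qedhere \]
\end{proof}

\section{Generalizations}\label{sec:gen}

Theorem \ref{vanishing} also controls the Hodge decomposition. Let $h^{p,q}_{(2)}(\hat X)$ be the von Neumann dimension of the space of $L^2$-harmonic $(p,q)$-forms on $\hat X$.

\begin{theorem}\label{hodge}
If $\Gamma_n(X)$ is torsion-free, then $h^{p,q}_{(2)}(\hat X)\in\Z$ for all $p$ and $q$.
\end{theorem}

\begin{proof}
Take $\Gamma^0=\Gamma$, and put $X_m=\hat X/\Gamma^m$ and $S_m=\hat S/\Gamma^m$. Kazhdan's heat kernel inequality gives $\limsup h^{p,q}(X_m)/d_m\le h^{p,q}_{(2)}(\hat X)$. By L\"uck's theorem the sums over $p+q=j$ converge to $b_j^{(2)}$. So each quotient $h^{p,q}(X_m)/d_m$ converges to $h^{p,q}_{(2)}(\hat X)$ (compare \cite{DL}).

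By Saito's form of the decomposition theorem \cite{Sa}, each $P_i=\pH^i(R\sh_*\Q_X)$ underlies a pure Hodge module. The graded pieces $\mathcal C_{p,i}$ of its filtered de Rham complex are bounded complexes with coherent cohomology, and
\[ R\sh_*\Omega^p_X[-p]\cong\bigoplus_i\mathcal C_{p,i}[-i]. \]

Pull these objects back to $S_m$. The spectral sequence of the filtration gives
\[ \sum_ph^a(S_m,\mathcal C_{p,i})\ge h^a(S_m,P_i). \]
Summed over $a$ and $i$, both sides equal the total Betti number of $X_m$. So equality holds throughout. By Theorem \ref{vanishing}, $h^a(S_m,\mathcal C_{p,i})=o(d_m)$ for $a\ne0$. Hence
\[ h^{p,q}(X_m)=\chi(S_m,\mathcal C_{p,p+q})+o(d_m). \]

Coherent Euler characteristics are multiplicative in finite \'etale covers of $S$. This follows by d\'evissage from the Riemann--Roch theorem on projective manifolds over $S$. Therefore $h^{p,q}_{(2)}(\hat X)=\chi(S,\mathcal C_{p,p+q})\in\Z$.
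\end{proof}

One may ask whether Theorem \ref{main} holds for every linear quotient of $\pi_1(X)$. Section \ref{sec:padic} applies to such quotients unchanged. Proposition \ref{vhs}, however, uses that a representation still factors through $\Gamma$ after it has been deformed to a variation of Hodge structure. For this reason our proof covers only the quotients $\Gamma_n(X)$.

\end{document}
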